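\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\z{\mathfrak z}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathcal A}
\newcommand\V{\mathcal V}
\newcommand\D{\Delta}
\renewcommand\a{\alpha}
\renewcommand\l{\lambda}
\newcommand\e{\epsilon}
\newcommand\ii{\sqrt{-1}}
\newcommand\vac{\mathbf 1}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{A classification of $W$--algebras by their unitary modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
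\begin{abstract}
We classify the conformal vertex algebras with finitely many even strong generators and a non-zero invariant Hermitian form for which a positive proportion of the lowest weights is unitary. Each of them is a tensor product of free bosons, of principal $W$--algebras at explicit levels, and of at most five exceptional algebras, attached to the Coxeter groups $I_2(5)$, $I_2(8)$, $I_2(12)$, $H_3$, $H_4$. No Lie algebra, free field realization or deformation is assumed.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the converse of the unitarity theorems for $W$--algebras. We start from an arbitrary vertex algebra with many unitary modules, and we recover from it a root system and a level.

Let $V$ be a purely even, $\Z_+$--graded conformal vertex algebra with a conjugate linear involution $\phi$ and a non-zero $\phi$--invariant Hermitian form, in the sense of \cite{KMP1}. Suppose that $V$ is strongly generated by $U^1,\dots,U^n$, of conformal weights $d_1,\dots,d_n$. As we may, we take these generators quasiprimary with $\phi(U^i)=(-1)^{d_i}U^i$, so that $U^i_{-m}$ is adjoint to $U^i_m$. Call $w\in\R^n$ a \emph{unitary lowest weight} if some unitary positive energy module has a one--dimensional lowest energy subspace on which $U^i_0=w_i$. These weights form a closed set $\mathcal S(V)$. Our hypothesis is that this set has positive upper density:
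\begin{equation}\label{dens}
\limsup_{t\to\infty}\frac{\vol(\mathcal S(V)\cap B_t)}{\vol(B_t)}>0,\qquad B_t=\{w\in\R^n\mid |w_i|\le t^{d_i}\}.
\end{equation}
For the Virasoro vertex algebra, \eqref{dens} holds exactly when $c\ge1$ \cite{FQS}, \cite{KR}. Our main result is the following.

\begin{theorem}\label{main}
If \eqref{dens} holds, then $V$ is freely generated by the $U^i$, and is isomorphic to a tensor product of conformal vertex algebras from the following list.
\begin{enumerate}
\item[(a)] The Heisenberg vertex algebra $M(\C)$.
\item[(b)] The universal principal $W$--algebras $W^k(\g)$, where $\g$ is a simple Lie algebra and either $k+h^\vee\in\R_{<0}$, or $\g$ is simply laced and $|k+h^\vee|=1$.
\item[(c)] Exceptional algebras, at most one for each of the groups $I_2(5)$, $I_2(8)$, $I_2(12)$, $H_3$, $H_4$. Their generators have weights
$$(2,5),\quad(2,8),\quad(2,12),\quad(2,6,10),\quad(2,12,20,30),$$
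and the first three have central charges $134+60\sqrt5$, $350+252\sqrt2$, $806+468\sqrt3$.
\end{enumerate}
Conversely, every tensor product of algebras from this list satisfies \eqref{dens}, for suitable $\phi$ and generators.
\end{theorem}

Unitarity has mostly been studied for algebras given in advance by quantum Hamiltonian reduction. Minimal $W$--algebras are treated in \cite{KMP1}, \cite{KMP2}, the $W_3$--algebra in \cite{CTW}, and the vacuum modules of the algebras in (b) in \cite{KMP3}. The new part of Theorem \ref{main} is that the list is complete.

The problem of classifying $W$--algebras from axioms goes back to the physics literature. Bowcock and Watts \cite{BW} attached a Lie algebra to a family of $W$--algebras having a suitable limit as $c\to\infty$. Their method does not apply to a single vertex algebra. Algebras with two generators, of weights $2$ and $d$, were studied for $d\le11$ by solving the Jacobi identity on a computer \cite{Bl}, \cite{KW}, \cite{EHH}. The first two central charges in (c) occur there as isolated solutions, which gives an independent check of our formulas.

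Two questions are not settled here. We do not construct the algebras in (c); we prove that each is unique if it exists. Also, we do not know whether \eqref{dens} holds for every freely generated unitary vertex algebra.

The first step of the proof is Proposition \ref{group}: Zhu's $C_2$--algebra of $V$ is the ring of invariants of a finite real reflection group $W$. It rests on the theorem of Dubrovin and Novikov \cite{DN}, and on ideas from the theory of Laplacian algebras \cite{MR}. In Section \ref{loc} we localize $V$ over $\h/W$, in the spirit of \cite{AKM}. Near a generic point of a wall, $V$ is a product of free bosons and a Virasoro algebra of some central charge $c_\a$.

In Section \ref{verma} we deduce a determinant formula for the invariant form on Verma modules, and show that \eqref{dens} means $c_\a\ge1$ for all $\a$. Section \ref{ex} deals with principal $W$--algebras. In Section \ref{two} we find the possible $c_\a$ for dihedral groups. In Section \ref{end} we show that $W$ and the $c_\a$ determine $V$, and we prove Theorem \ref{main}.

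Vertex algebras are over $\C$. We write $P_n(N)$ for the number of $n$--coloured partitions of $N$.

\section{Setup}
\subsection{Basic definitions}
All vertex algebras are purely even and graded by weight, $V=\bigoplus_{\D\in\Z_+}V_\D$, with $V_0=\C\vac$ and $\dim V_\D<\infty$. A conformal vertex algebra has a Virasoro vector $L$ such that $L_{-1}=T$ and $L_0$ gives the grading. We always assume $L_1V_1=0$. By \cite{KMP1}, this is the condition for the existence of a non-zero invariant Hermitian form.

Given a conjugate linear involution $\phi$ fixing $L$, put $a^*=(-1)^{L_0}\phi(a)$. Then
\begin{equation}\label{star}
(a_{(m)}b)^*=(-1)^{m+1}a^*{}_{(m)}b^*.
\end{equation}
A Hermitian form on a module is invariant if $(e^{L_1}a^*)_{-m}$ is adjoint to $a_m$ for all $a,m$. The module is unitary if it has a positive definite invariant form.

Let $\h$ be the complexification of a Euclidean space $\h_\R$, and let $M(\h)$ be the Heisenberg vertex algebra, with $[x_\l y]=\l(x|y)$ and $x^*=\bar x$. If $(\a|\a)=2$, the element
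\begin{equation}\label{miura}
L_{\a,q}=\tfrac14:\!\a\a\!:+\tfrac{\ii\,q}{2}\,T\a
\end{equation}
generates the universal Virasoro vertex algebra $Vir^c$, with $c=1+6q^2$. Write $q=b+b^{-1}$. For the Verma module of lowest weight $h=(q^2+x^2)/4$, the Kac determinant at level $N$ is a positive multiple of
\begin{equation}\label{kac}
\prod_{r,s\ge1,\ rs\le N}\bigl(x^2+(rb+sb^{-1})^2\bigr)^{P_1(N-rs)}.
\end{equation}
The form is positive semidefinite if $c\ge1$ and $h\ge0$ \cite{KR}.

\subsection{The filtration by derivatives}
Let $F^p$ be the span of the normally ordered monomials in the $T^kU^i$ which contain at least $p$ derivatives. By \cite{Li1}, $F^p{}_{(m)}F^q\subset F^{p+q-m-1}$, and $\gr V$ is a commutative differential algebra generated by the Poisson algebra $R_V=V/F^1$. We call $p$ the \emph{degree}, as opposed to the weight, and we write $\bar a$ for the symbol of $a$. The Zhu algebra is filtered by weight, and there is a surjection of Poisson algebras $R_V\to\gr Zhu(V)$ \cite{DK2}.

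Suppose that the Poisson bracket of $R_V$ is zero. Then so is the $\l$--bracket it generates on $\gr V$, that is,
\begin{equation}\label{filt}
F^p{}_{(m)}F^q\subset F^{p+q-m+1},\qquad m\ge0.
\end{equation}
Taking symbols in this degree gives a new Poisson vertex algebra structure on $\gr V$, which is the one we use. For $a,b\in R_V$ it has the form
$$\{a_\l b\}=a_{(0)}b+\l\,\gamma(a,b),$$
where $\gamma$ is a symmetric biderivation of $R_V$ of weight $-2$.

\subsection{Modes on the cylinder}\label{cyl}
Let $\mathcal R$ be Zhu's operator for the change of coordinate $e^x-1$, and put $a[m]=(\mathcal Ra)_m$. By \cite[\S4]{Z} and \cite[\S5]{Li2}, a positive energy module is the same as a $\Z_+$--graded space with operators $a[m]$ of degree $-m$, linear in $a$, such that
\begin{gather}
\vac[m]=\delta_{m,0},\qquad (Ta)[m]=-m\,a[m],\qquad
\bigl[a[m],b[l]\bigr]=\sum_{j\ge0}\frac{m^j}{j!}(a_{(j)}b)[m+l],\label{c1}\\
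(:\!ab\!:)[m]=\sum_{l<0}a[l]b[m-l]+\sum_{l\ge0}b[m-l]a[l]+\sum_{j\ge0}\beta_j(a_{(j)}b)[m].\label{c2}
\end{gather}
Here $\beta_j$ is the constant term at $x=0$ of $\sum_{l\ge0}l^je^{-lx}/j!$. These relations do not involve the grading of $V$.

One has $L[0]=L_0-c/24$. Since $e^x-1=y/(1-y/2)$ with $y=2\tanh(x/2)$ odd, $\mathcal R=e^{L_1/2}\exp(\sum_{j>0}r_jL_{2j})$ with $r_j$ real. Hence invariance of a Hermitian form means that $a^*[-m]$ is adjoint to $a[m]$. Also $U^i_0=(\mathcal R^{-1}U^i)[0]$, and $\mathcal R^{-1}U^i$ is fixed by $*$.

\section{The reflection group}
The algebra $\A(\h)=\gr M(\h)$ consists of the differential polynomials in orthonormal coordinates $u^a$, with $\{u^a{}_\l u^b\}=\delta_{ab}\l$. Let $W\subset O(\h_\R)$ be a finite reflection group, possibly with non-zero fixed vectors, and let $w^i$ be real basic invariants. The differential polynomials in the $w^i$ form a subalgebra $\A(\h/W)$. It is closed under the bracket, because the invariant $1$--forms are generated by the $dw^i$.

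\begin{definition}
A vertex algebra $V$ is \emph{of type} $(\h,W)$ if the Poisson bracket of $R_V$ is zero and $\gr V$ is identified with $\A(\h/W)$, as a Poisson vertex algebra graded by weight and degree. It is \emph{real} if it is conformal and has an involution $\phi$ such that $*$ fixes the $w^i\in R_V$. An isomorphism is \emph{strict} if it induces the identity on $\A(\h/W)$.
\end{definition}
Such an algebra is freely generated by any homogeneous lifts $U^i$ of the $w^i$.

\begin{proposition}\label{group}
If \eqref{dens} holds, then $V$ is real of some type $(\h,W)$, and the $\bar U^i$ are basic invariants.
\end{proposition}
\begin{proof}
\emph{Step 1: positivity of $\gamma$.} The set $\mathcal S(V)$ has positive measure, so it is Zariski dense. The ordered monomials in the $U^i$ span $Zhu(V)$, and their eigenvalues are linearly independent functions on $\mathcal S(V)$. Hence $Zhu(V)$ and $R:=R_V$ are polynomial algebras in $n$ variables $w^i$, and the Poisson bracket of $R$ is zero. For $a\in V_\D$, the eigenvalue of $a_0$ on a lowest weight vector $v$ is $\bar a(w)$ plus terms of weight less than $\D$.

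If $(v,v)=1$, then $(U^i_{-1}v,U^j_{-1}v)$ is the eigenvalue on $v$ of
$$[U^i_1,U^j_{-1}]-[U^i_0,U^j_0]=\sum_{m\ge1}\binom{d_i-1}{m-1}(U^i{}_{(m)}U^j)_0 .$$
Its part of weight $d_i+d_j-2$ is $\gamma^{ij}=\gamma(w^i,w^j)$. Put $t\cdot w=(t^{d_i}w_i)$. If $t\cdot w\in\mathcal S(V)$ for arbitrarily large $t$, then the matrix $\gamma(w)$ is positive semidefinite. By \eqref{dens} and Fatou's lemma, this happens on a set of positive measure. The set $\{\gamma\ge0\}$ is semialgebraic, so it contains a non-empty open set $O\subset\R^n$. We may assume that $\gamma$ has its generic rank $r$ everywhere on $O$.

\emph{Step 2: flat leaves.} By \eqref{star}, the map equal to $(-1)^k*$ in degree $k$ is a conjugate linear automorphism of $\gr V$ fixing the $w^i$. So $\gr V$ has a real form $\A/I$, where $\A$ is the algebra of real differential polynomials in the $w^i$, and $I$ is zero in degree $0$. Lift the bracket to a homogeneous skew-symmetric $\l$--bracket on $\A$. Then $I$ is an ideal for it, and the Jacobi identity holds modulo $I$.

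Identify elements of degree $1$ with $1$--forms. For real $a,b\in R$ put $\nabla a=\gamma(a,\cdot)$ and write $a_{(0)}b=db\circ H_a$, where $H_a$ is a polynomial endomorphism of the tangent bundle. For a $1$--form $\theta$ we have $a_{(2)}\theta=-\theta_{(2)}a=2\theta(\nabla a)$. Skew-symmetry and the commutator formulas for $[a_{(0)},c_{(2)}]b$ and $[a_{(1)},b_{(1)}]c$ give
$$db(H_a\nabla c)=dc(H_a\nabla b),\qquad[\nabla a,\nabla b]=H_b\nabla a-H_a\nabla b.$$
Thus the distribution $\operatorname{im}\gamma$ is stable under all $H_a$ and is integrable on $O$. The bracket therefore restricts to the differential polynomials on any local leaf $S$, and its leading coefficient is a Riemannian metric on $S$.

The restriction of $I$ to $S$ is zero. Otherwise take a non-zero element $f$ of least degree in it, and let $m\ge1$ be the highest order of a derivative in $f$. Use $r$ of the $w^i$ as coordinates on $S$. Then
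$$w^i{}_{(m+1)}f=(m+1)!\sum_j\gamma^{ij}\,\partial f/\partial(T^mw^j)$$
is non-zero for some $i$ and has smaller degree, a contradiction.

So the Jacobi identity holds on $S$. By \cite{DN} the metric is flat, and $\{u^a{}_\l u^b\}=\delta_{ab}\l$ in flat orthonormal coordinates. In particular $H_a$ acts on $TS$ as the Hessian of $a|_S$.

\emph{Step 3: the leaves are open.} Let $\square a$ be the trace of $H_a$ on $\operatorname{im}\gamma$. It is a rational function. It is also a sum of eigenvalues of a polynomial matrix, hence integral over $R$. So $\square a\in R$. The operator $\square$ has weight $-2$ and restricts to the Laplacian of each leaf. As in the Bakry--\'Emery calculus, define elements of $R$ by
$$\Gamma_0(a,b)=ab,\qquad2\Gamma_{k+1}(a,b)=\square\Gamma_k(a,b)-\Gamma_k(\square a,b)-\Gamma_k(a,\square b).$$
On a leaf, $\Gamma_k(a,b)$ is the scalar product of the tensors of $k$-th derivatives of $a$ and $b$.

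Let $a$ be real of weight $d$. Then $\Gamma_{d+1}(a,a)$ has negative weight, hence is zero. So $a|_S$ is a polynomial in the $u^a$. Since $\bar L_{(0)}=T$ and $\gamma(\bar L,a)=d\,a$, we can choose the origin so that $\bar L=\frac12(u|u)$, and then $a|_S$ is homogeneous of degree $d$. Now $\Gamma_d(a,a)$ is a constant, and it is zero if and only if $a|_S=0$. So if $a$ vanishes on one leaf, it vanishes on all of them, and $a=0$. Hence $r=n$, $I=0$, and $R\subset\C[\h]$ with $\h=\C^n$.

\emph{Step 4: the group.} This step is a case of a theorem of \cite{MR}; here is a direct argument. If $f\in R$ is real of weight $d$, then $\Gamma_d(f,a)=d!\,f(\partial)a$. So $R$ is stable under multiplication by $f$ and under $f(\partial)$, its adjoint for the Fischer product. The orthogonal projection $\C[\h]\to R$ is then $R$--linear, whence $R=\operatorname{Frac}(R)\cap\C[\h]$.

Let $\pi=(w^1,\dots,w^n):\h\to\C^n$, and let $W$ be the finite group of all $\sigma\in O(\h)$ with $\pi\sigma=\pi$. A local branch of $\pi^{-1}\pi$ at a generic point is an isometry preserving $(u|u)$, so it lies in $W$. Hence $W$ is transitive on generic fibres, and $R=\C[\h]^W$. The group $W$ is stable under complex conjugation. For $\sigma\in W$ the matrix $\bar\sigma^{-1}\sigma$ is positive Hermitian of finite order, so $\sigma$ is real. By the Chevalley--Shephard--Todd theorem, $W$ is a reflection group.
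\end{proof}

\section{Localization}\label{loc}
Let $V$ be of type $(\h,W)$, and let $X=\h/W\cong\C^n$, with the analytic topology. Put $x_i=U^i_{(-1)}$. For each monomial $m$ in the $T^kw^i$, $k\ge1$, fix a normally ordered lift $\hat m$. We identify the vector spaces $\A(\h/W)=\bigoplus_k\A_k$ and $V$ by
$$(w^1)^{j_1}\cdots(w^n)^{j_n}m\longmapsto x_1^{j_1}\cdots x_n^{j_n}\hat m .$$
Each $\A_k$ is a free $R_V$--module of finite rank. For $\Omega\subset X$ open, put $\A_k(\Omega)=\mathcal O(\Omega)\otimes_{R_V}\A_k$ and $\V(\Omega)=\prod_k\A_k(\Omega)$.

\begin{lemma}\label{sheaf}
(a) The components $\A_p\times\A_q\to\A_k$ of the products of $V$ are bidifferential operators. Hence the products extend to the sheaf $\V$.

(b) Let $\V'$ be the sheaf of a second such algebra, and let $\Phi:V\to\V'(\Omega')$ preserve $\vac$ and all products. Let $f:\Omega'\to X$ be given by the degree $0$ parts $f^i$ of the $\Phi(U^i)$. Then $\Phi$ extends, by differential operators, to homomorphisms $\V(\Omega)\to\V'(f^{-1}\Omega)$.
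\end{lemma}
\begin{proof}
(a) Give the mode $a_{(j)}$, $a\in F^p$, the degree $p-j-1$. A mode of degree $e$ maps $F^q$ to $F^{q+e}$. The commutator of modes of degrees $e,e'$ is a sum of modes of degree greater than $e+e'$. Put $E(t)=e^{t_1x_1}\cdots e^{t_nx_n}$, so that $E(t)\hat m$ corresponds to $e^{\sum t_iw^i}m$. Call a series \emph{tame} if modulo each $F^N$ it is polynomial in the parameters. The Campbell--Hausdorff formula gives two facts.
\begin{enumerate}
\item[(i)] Every mode preserves the series of the form $E(t)v(t)$ with $v$ tame.
\item[(ii)] If each $y_i-x_i$ is a sum of modes of positive degree, then $e^{s_1y_1}\cdots e^{s_ny_n}E(t)=E(s+t)Z(s,t)$, where $Z$ is tame and $Z-1$ raises the filtration.
\end{enumerate}
Differentiating (ii) with $y_i=x_i$, and using descending induction on the filtration, we see that the series in (i) correspond to $e^{\sum t_iw^i}$ times tame series. Now
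$$Y(E(s)\hat m,z)=e^{s_1U^1(z)_+}\cdots e^{s_nU^n(z)_+}\,Y(\hat m,z)\,e^{s_nU^n(z)_-}\cdots e^{s_1U^1(z)_-}.$$
Apply this to $E(t)\hat m'$, fix a power of $z$, and work modulo $F^N$. Consider the filtration degree minus the exponent of $z$. No factor lowers this number, and each $U^i(z)_-$ raises it. So only finitely many products of modes from $Y(\hat m,z)$ and from the factors to its right contribute. By (i) and (ii), the result is $e^{\sum(s_i+t_i)w^i}$ times a polynomial in $s,t$. This is the assertion.

(b) The operator $\Phi(U^i)_{(-1)}$ is multiplication by $f^i$ plus differential operators raising the degree. Hence $\Phi(E(t)\hat m)$ is $e^{\sum t_if^i}$ times a tame series, which is the assertion.
\end{proof}

The Borcherds identity and \eqref{filt} hold in $\V$, being identities between differential operators. The product $a_{(m)}b$ need not vanish for large $m$, but the infinite sums in the Borcherds identity converge in the filtration. Isomorphisms of such sheaves are always given by differential operators in each degree.

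For $p\in\h$ let $W_p$ be its stabilizer. If $B$ is a small ball centred at $p$, then $B/W_p$ is an open subset of $X$, which we call \emph{standard}. Let $Z\subset X$ be the image of the points whose stabilizer has rank at least $3$. Let $\mathcal D_k$ be the sheaf of derivations of degree $k$ of the Poisson vertex algebra $\gr\V$.

\begin{lemma}\label{der}
Let $k\ge1$.

(a) If $\Omega$ is standard, every $\delta\in\mathcal D_k(\Omega)$ equals $h_{(0)}$ for some $h\in\A_{k-1}(\Omega)$.

(b) $H^1(X\setminus Z,\mathcal D_k)=0$.
\end{lemma}
\begin{proof}
(a) Away from the walls, this is the vanishing in positive degree of the first Poisson cohomology of a constant bracket \cite{G}. It says that locally $\delta u^a=T\eta^a$, where $(\eta^a)$ is the variational derivative of some $h$. Near a generic point of a wall $u^1=0$, we use the coordinates $\ell=\frac12(u^1)^2,u^2,\dots,u^n$ on $X$.

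Let $k=1$. The $\delta u^a$ are closed $1$--forms, holomorphic across the wall for $a\ge2$. Moreover $\delta u^1=\delta\ell/u^1=f_1du^1+\sum_{a\ge2}f_a\,du^a/u^1$ with $f_a$ holomorphic. A closed form of this shape has no pole. By Hartogs' theorem all $\delta u^a$ are holomorphic on $B$. So $\delta u^a=d(\partial h/\partial u^a)$ with $h\in\mathcal O(B)$, and we average $h$ over $W_p$.

Let $k\ge2$. Then $T$ has a left inverse on $\A_{k-1}$ which is a differential operator. Indeed, the derivation $K:T^lw^i\mapsto l(l-1)T^{l-1}w^i$ satisfies $[K,T]=2j$ in degree $j$. By induction, $KT$ is killed in each positive degree by a polynomial with positive roots.

Hence $\eta$ is unique, and defines a closed variational $1$--form $\psi$ on the complement of the walls in $\Omega$. Near a generic point of a wall, its components satisfy
$$T\psi_a=\delta u^a\quad(a\ge2),\qquad u^1T(u^1\psi_1)=2\ell\,T\psi_1+(T\ell)\psi_1=\delta\ell .$$
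So $\psi_a$ is holomorphic for $a\ge2$, and $\psi_1$ is meromorphic. A leading pole $\ell^{-m}f$ of $\psi_1$ would give the pole $(1-2m)\ell^{-m}(T\ell)f$ in $\delta\ell$. Thus $\psi$ has no poles, and it extends to $\Omega$. The homotopy formula of the variational complex gives $h$.

(b) We use Scheja's theorem \cite{S}: $H^1(\C^n\setminus Z,\mathcal O)=0$ if $Z$ is analytic of codimension at least $3$. For $k\ge2$, (a) identifies $\mathcal D_k$ with the sheaf of closed variational $1$--forms of degree $k-1$. All variational $1$--forms of this degree form a free $\mathcal O$--module, so a \v Cech cocycle can be written as $\psi_i-\psi_j$. The differentials of the $\psi_i$ glue to a closed variational $2$--form. It extends to $X$, so it is the differential of a global $\psi$. The forms $\psi_i-\psi$ are closed and trivialize the cocycle.

For $k=1$, $\mathcal D_1$ is the invariant part of the direct image of $\mathcal O_\h/(\text{affine functions})$. On the preimage of $X\setminus Z$, both $H^1(\mathcal O)$ and $H^2(\C)$ vanish. The claim follows.
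\end{proof}

By (a), a strict automorphism of $\V$ over a standard set is a convergent product of automorphisms $\exp(h_{(0)})$.

\begin{proposition}\label{model}
Let $V$ be conformal and let $p\in\h$. Put $\z=\h^{W_p}$. There is a conformal vertex algebra $V^p$ of type $(\z^\perp,W_p)$ such that, near $p$, $\V$ is strictly isomorphic to the sheaf of $M(\z)\otimes V^p$. One can choose $V^p$ depending only on $W_p$, and real if $V$ is real.
\end{proposition}
\begin{proof}
Let $\Omega=B/W_p$ be standard. The function $(p|u)\in\mathcal O(\Omega)$ has zero $0$--th product in $\gr\V$. Let $J$ be a lift of it. If $J_{(0)}\ne0$, its leading term lies in $\mathcal D_k(\Omega)$ with $k\ge2$. It equals $h_{(0)}$ by Lemma \ref{der}, and we replace $J$ by $J-h$. In the limit, $J_{(0)}=0$.

Put $\tilde L=L-J+\frac12(p|p)\vac$ and $D=\tilde L_{(1)}$. Since $\tilde L_{(0)}=T$,
$$[D,a_{(m)}]=(Da)_{(m)}-(m+1)a_{(m)}.$$
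The symbol of $\tilde L$ is $\frac12(u-p|u-p)$. So $D$ acts on $\gr\V(\Omega)$ as the weight operator centred at $p$. On each $\A_k(\Omega)$, the operator $D-d$ is zero on a finite--dimensional subspace and bijective on a complement. This subspace is zero for $k>d$.

Let $V'_d\subset\V(\Omega)$ be the generalized $d$--eigenspace of $D$. It follows that $V'=\bigoplus_dV'_d$ is a vertex algebra of type $(\h,W_p)$, in the coordinate $u-p$. By Lemma \ref{sheaf}(b), its sheaf near $0$ is isomorphic to $\V$ near $p$. In particular, elements of $\V(\Omega)$ have Taylor components in the $V'_d$. The component $L'\in V'_2$ of $\tilde L$ satisfies $L'_{(0)}=T$ and $L'_{(1)}=D$ on $V'$.

A derivation of $V'$ which preserves the weight and raises the filtration is zero. Indeed, by Lemma \ref{der} its leading term is $h_{(0)}$ with $h$ of weight $1$, and such an $h$ is a linear function. This applies to the nilpotent part of $D$, and to $y_{(0)}$ for $y\in V_1'$. Hence $L'$ is a Virasoro vector, and $V'=M(\z)\otimes V^p$, where $V^p$ is the commutant of $V'_1\cong\z$. As $V^p_1=0$, the component of $L'$ in $V^p_2$ is a Virasoro vector of $V^p$.

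The automorphisms $y\mapsto y+(y|p')\vac$ of $M(\z)$, $p'\in\z$, show that the sheaf of $V'$ is invariant under translations by $\z$. Translating by $p$, we get a strict isomorphism. This invariance also shows that the points of $\{p'\mid W_{p'}=W_p\}$ near which $V^p$ can be used form an open and closed subset. That set is connected and contains real points.

Finally, let $V$ and $p$ be real. Then $*$ extends to $\V(\Omega)$, and we replace $J$ by $\frac12(J+J^*)$. Now $*$ commutes with $D$, so it preserves $V'$, $L'$ and $V^p$.
\end{proof}

Let $\Sigma$ be the set of roots of $W$, all normalized by $(\a|\a)=2$, and let $\Sigma_+$ be a positive system. For a generic point $p$ of the wall $\a^\perp$, we have $V^p=Vir^{c_\a}$ for some $c_\a$, which is real if $V$ is. Write
$$c_\a=1+6q_\a^2,\qquad q_\a=b_\a+b_\a^{-1}.$$

\section{Invariant Hermitian forms on Verma modules}\label{verma}
Let $V$ be conformal of type $(\h,W)$.

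\begin{proposition}\label{HC}
The algebra $Zhu(V)$ is isomorphic to $\C[\h]^W$. At the point $\mu\in\h$, the operator $a[0]$ acts by $\chi(a)(\mu)$, where $\chi(a)$ is an invariant polynomial. For $a\in V_\D$, it equals the image of $a$ in $R_V$ plus terms of degree less than $\D$. Moreover $\chi(L)=\frac12(\mu|\mu)-\frac n{24}$. If $V$ is real, then $\chi(a^*)=\overline{\chi(a)}$ on $\h_\R$.
\end{proposition}
\begin{proof}
Let $\mathcal M$ be the sheaf of $M(\h)$. For $f\in M(\h)_\D$, the eigenvalue of $f[0]$ on the lowest vector of the Fock module of momentum $\mu$ is a polynomial in $\mu$. Let $o_k(f)$ be its component of degree $\D-k$. By \eqref{c2} and Wick's theorem, $o_k$ is a differential operator with constant coefficients. So it extends to a map $\mathcal M\to\mathcal O_\h$. By \eqref{c1}, it kills all $Tf$ and all $h_{(0)}f$.

Call a homomorphism $\Phi:V\to\mathcal M(B)$ a \emph{realization} if it induces the inclusion $\A(\h/W)\subset\A(\h)$. By Proposition \ref{model} and \eqref{miura}, realizations exist near every $p$ with $W_p$ of rank at most $1$. On a small ball away from the walls, two of them differ by a product of automorphisms $\exp(h_{(0)})$. Hence the functions $\chi_k(a)=o_k(\Phi(a))$ do not depend on $\Phi$. They glue outside a set of codimension $2$, and so extend to $\h$.

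Realizations are permuted by $W$, by dilations, and by $*$ in the real case. So, for $a\in V_\D$, $\chi_k(a)$ is an invariant polynomial of degree $\D-k$. The sum $\chi=\sum_k\chi_k$ has the stated leading term and reality property. Away from the walls, $\Phi(L)$ differs from the Virasoro vector of $M(\h)$ by an element $y\in F^1$ with $y_{(0)}=0$. Such an element is a total derivative, by induction on the degree. This gives $\chi(L)$.

Now let $W_p$ have rank at most $1$, and let $V'=M(\z)\otimes V^p$. For $a\in V_\D$ let $a^{(d)}\in V'_d$ be its Taylor components at $p$. Take the Verma module of $V'$ with the same lowest weight as the Fock module of indeterminate momentum $\nu$, and extend scalars to $\C[\nu]((\e))$. Set
\begin{equation}\label{pull}
a[m]=\sum_{d\ge0}\e^{d-\D}\,a^{(d)}[m].
\end{equation}
The relations \eqref{c1}, \eqref{c2} hold for each power of $\e$, so this is a $V$--module. On its lowest vector, $a[0]$ acts by
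$$\sum_k\e^{k-\D}\chi_k(a)(p+\e\nu)=\chi(a)(\e^{-1}p+\nu).$$
Hence $\chi$ induces a filtered algebra homomorphism $Zhu(V)\to\C[\h]^W$. The composite of $R_V\to\gr Zhu(V)$ with its associated graded map is the identity, so it is an isomorphism.
\end{proof}

Let $\mathbb M(\mu)$ be the Verma module with lowest weight $\mu$ and lowest vector $v$. Its level $N$ is spanned by the $P_n(N)$ ordered monomials $U^{i_1}[-m_1]\cdots U^{i_r}[-m_r]v$. Let $G_N(\mu)$ be the matrix pairing them with the operators $U^{i_r}[m_r]\cdots U^{i_1}[m_1]$. Its entries lie in $\C[\h]^W$. If $V$ and $\mu$ are real, $\mathbb M(\mu)$ has an invariant Hermitian form \cite[\S6]{KMP1}, and $G_N(\mu)$ is its Gram matrix.

For principal $W$--algebras the following formula is well known.

\begin{theorem}\label{det}
Up to a non-zero constant, which is positive if $V$ is real,
\begin{equation}\label{detf}
\det G_N(\mu)=\prod_{\a\in\Sigma_+}\ \prod_{rs\le N}\bigl((\mu|\a)^2+(rb_\a+sb_\a^{-1})^2\bigr)^{P_n(N-rs)}.
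\end{equation}
For generic $\mu$ with $(\mu|\a)=\ii\,q_\a$, the module $\mathbb M(\mu)$ has a singular vector of level $1$ and weight $\mu-\ii\,b_\a^{-1}\a$.
\end{theorem}
\begin{proof}
If $p$ lies on no wall, then \eqref{pull} gives, for $m\ne0$,
$$\e^{d_i-1}U^i[m]=\sum_a\frac{\partial w^i}{\partial u^a}(p)\,u^a[m]+O(\e).$$
The Jacobian matrix is invertible, and $\sum_i(d_i-1)=|\Sigma_+|$. So $\det G_N$ is non-zero of degree $2|\Sigma_+|\sum_{rs\le N}P_n(N-rs)$. If $V$ and $p$ are real, we also see that $G_N(tp)$ is positive definite for large $t$.

Next let $p$ be generic in $\a^\perp$, and let $G'_N$ be the Gram matrix for $M(\a^\perp)\otimes Vir^{c_\a}$. Expanding by \eqref{pull}, we get
\begin{equation}\label{factor}
G_N(\e^{-1}p+\nu)=C_1\,G'_N(\nu)\,C_2,
\end{equation}
with square matrices $C_1,C_2$ over $\C[\nu]((\e))$. By \eqref{kac}, the factor of \eqref{detf} indexed by $\a$ divides $\det G_N$. These factors are coprime, and the degrees agree. This proves \eqref{detf}.

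The remaining factors are units at $\mu=\e^{-1}p+\nu$, so $C_1$ and $C_2$ are invertible. Thus the module \eqref{pull} is the Verma module. The singular vector is the Virasoro singular vector of level $1$ at $h=0$.
\end{proof}

Formula \eqref{detf} shows that $c_\a$ does not depend on the local isomorphism used to define it, and is constant on $W$--orbits. In particular the numbers $c_\a$ of $V^p$ are those of $V$.

\begin{proposition}\label{unit}
If $V$ is real, the following are equivalent:
\begin{enumerate}
\item[(i)] \eqref{dens} holds;
\item[(ii)] $c_\a\ge1$ for all $\a$;
\item[(iii)] the form on $\mathbb M(\mu)$ is positive semidefinite for all $\mu\in\h_\R$.
\end{enumerate}
\end{proposition}
\begin{proof}
The eigenvalues of the $U^i_0$ define a real polynomial map $w(\mu)$, and $t^{-1}\cdot w(t\mu)$ tends to the quotient map $\pi(\mu)$ as $t\to\infty$. If $u$ lies on no wall and $\pi(u)$ is real, then $\bar u=\sigma u$ with $\sigma\in W$, $\sigma^2=1$. The signature of $\gamma$ at $\pi(u)$ is that of $\sigma$. So the set where $\gamma$ is positive definite is the image of an open chamber of $\h_\R$. By Step 1 of Proposition \ref{group} and the inverse function theorem, (i) says that the $\mu$ with positive semidefinite form have positive upper density in $\h_\R$. In particular (iii) implies (i).

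Suppose (ii) fails. We use the sign of the determinant, as in \cite{FQS}. For each $\a\in\Sigma_+$ with $c_\a<1$, write $b_\a=\ii\,\beta_\a$ with $\beta_\a>1$. Let $N_\a(\mu)$ be the least $N\ge1$ with $N\beta_\a-\beta_\a^{-1}>|(\mu|\a)|$. Outside a set of density zero, no determinant vanishes at $\mu$, and $N=\min_\a N_\a(\mu)$ is large and is attained by a single $\a$.

For $\beta>1$ we have $|r\beta-s/\beta|\le rs\beta-1/\beta$. If $rs=N$ is large and $s\ge2$, then
$$|r\beta-s/\beta|\le\max(N\beta/2,N/\beta)<(N-1)\beta-1/\beta .$$
So the roots with $c_\a<1$ contribute exactly one negative factor to \eqref{detf}, that with $(r,s)=(N,1)$, and its exponent is $1$. Each other root contributes a positive number. Hence $\det G_N(\mu)<0$, and (i) fails.

Suppose (ii) holds. If $c_\a>1$, then $rb_\a+sb_\a^{-1}$ has non-zero real part. So the real zeros of $\det G_N$ lie on hyperplanes parallel to walls with $c_\a=1$. By \eqref{factor}, the elementary divisors of $G_N$ along such a hyperplane are those of $G'_N$. They have even orders, since $G'_N$ is positive semidefinite on $\h_\R$. So the signature of $G_N$ does not change across the hyperplane. As $G_N$ is positive definite somewhere, (iii) follows.
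\end{proof}

\section{Examples: principal $W$--algebras}\label{ex}
Let $\g$ be a simple Lie algebra with Weyl group $W$ and lacing number $r^\vee$, and let $k\ne-h^\vee$. Choose $b$ with $b^2=-(k+h^\vee)$. Put $b_i=b$ if the $i$-th simple root is long, and $b_i=\sqrt{r^\vee}\,b$ if it is short. Let $\a_i$ be this root rescaled to square length $2$, and let $q_i=b_i+b_i^{-1}$.

We recall the following from \cite[Ch.~15]{FB} and \cite{A}. The algebra $W^k(\g)$ is freely generated. The Miura map embeds it in $M(\h)$ and identifies its $C_2$--algebra with $\C[\h]^W$. For generic $k$, the image lies in the subalgebra $M_i$ generated by $\a_i^\perp$ and $L_{\a_i,q_i}$, for each $i$. By continuity this holds for all $k\neq-h^\vee$.

\begin{proposition}\label{DS}
We have $W^k(\g)=\bigcap_iM_i$. This algebra is of type $(\h,W)$, with $c_{\a_i}=1+6q_i^2$. It is real if all $q_i$ are real.
\end{proposition}
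\begin{proof}
The type is clear from the facts above. The symbol of an element of $\bigcap_iM_i$ is $W$--invariant, and is regular on $X$ at the generic point of each wall. So it lies in $\A(\h/W)$, which gives the equality. By Lemma \ref{sheaf}(b), the inclusion in $M_i$ induces a strict isomorphism of sheaves near a generic point of $\a_i^\perp$. This gives $c_{\a_i}$. If $q_i$ is real, then $M_i$ is stable under $*$.
\end{proof}

\section{Vertex algebras of rank two}\label{two}
In this section $V$ is real of type $(\C^2,I_2(d))$. We write $c_i,q_i,b_i$ for the parameters of the two simple roots, and we assume $c_i\ge1$, $q_i\ge0$. If $d$ is odd, the two roots are conjugate and we take $b_1=b_2$. Put $\tau=2\cos(\pi/d)$.

\begin{proposition}\label{dih}
Let $d\ge3$. The central charge of $V$ is
\begin{equation}\label{cc}
c=2+\frac{24(q_1^2+q_2^2+\tau q_1q_2)}{4-\tau^2}.
\end{equation}
If $d\ge4$, the $b_i$ are real. After inverting and renumbering them so that $b_1\ge b_2\ge1$, one of the following holds:
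\begin{enumerate}
\item $d=4$ or $6$, and $b_1b_2=\tau$ or $b_1/b_2=\tau$;
\item $d=5$, and $b_1^2=b_2^2=\tau$;
\item $d=8$ or $12$, and $b_1^2=\tau^2-1$, $b_1b_2=\tau$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: an identity at level $1$.} Let $L,U$ be quasiprimary generators, and let $h,w$ be the eigenvalues of $L_0,U_0$ on $v$. Then
$$U_0L_{-1}v=wL_{-1}v+(d-1)U_{-1}v,\qquad L_1L_{-1}v=2hv,\qquad L_1U_{-1}v=d\,wv .$$
The commutator $[U_0,U_{-1}]$ involves fields of weight less than $2d$. So the coefficient of $U_{-1}v$ in $[U_0,U_{-1}]v$ has weight less than $d$, and is a polynomial $e(h)$. The trace of $U_0$ at level $1$ is therefore $2w+e(h)$.

Suppose that $h\ne0$ and that there is a singular vector of level $1$, with $U_0$--eigenvalue $w'$. It spans the kernel of $L_1$. On the quotient by this kernel, $U_0$ acts by $w(1+d(d-1)/2h)$. Hence
\begin{equation}\label{lev}
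w'=w\Bigl(1-\frac{d(d-1)}{2h}\Bigr)+e(h).
\end{equation}

Put $\mu=\ii P$, $r=(P|P)$ and $K=(c-2)/12$. By Proposition \ref{HC}, $2h=K-r$. Up to a factor, $w$ is the harmonic invariant $S(P)$ of degree $d$ plus a polynomial in $h$. In orthonormal coordinates $(x,y)$ in which the $i$-th simple wall is $y=0$, we have $S=(-1)^{i-1}\mathsf S(x,y)$, where
$$\mathsf S(x,y)=\tfrac12\bigl((x+\ii y)^d+(x-\ii y)^d\bigr).$$
By Theorem \ref{det}, at $P=(x_i,y_i)$ there is a singular vector with parameter $(x_i,y_i')$, where
$$y_i=(b_i+b_i^{-1})/\sqrt2,\qquad y'_i=(b_i-b_i^{-1})/\sqrt2 .$$
Take $x_i^2=r-y_i^2$, with $x_1=x_2$ if $d$ is odd. Put $S_i=\mathsf S(x_i,y_i)$ and $S_i'=\mathsf S(x_i,y_i')$. Subtracting the two instances of \eqref{lev} cancels the unknown polynomials in $h$:
\begin{equation}\label{key}
(K-r)(S'_1+S'_2)=(K-d(d-1)-r)(S_1+S_2).
\end{equation}

\emph{Step 2: factorization.} Let $k$ run over the odd integers with $0<k<d$. Put
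$$t_k=\tan\frac{k\pi}{2d},\qquad A=\frac{y_1+y_2}2,\qquad B=\frac{y_1-y_2}2,$$
$$r_k=\frac{y_1^2+y_2^2+2y_1y_2\cos(k\pi/d)}{\sin^2(k\pi/d)}=A^2+B^2+A^2t_k^{-2}+B^2t_k^2 .$$
Then $S_1+S_2=2\prod_k(r-r_k)$ for even $d$, and there is an extra factor $x_1$ for odd $d$. Indeed, $S_i=r^{d/2}\cos d\theta_i$ if $y_i=\sqrt r\sin\theta_i$. The sum vanishes when $\theta_1+\theta_2=k\pi/d$, that is, at $r=r_k$. For generic $y_i$ the $r_k$ are distinct, and the leading terms agree.

Define $A',B',r_k'$ in the same way from the $y_i'$. Then $A'B'=AB$ and $A'^2+B'^2=A^2+B^2-2$. So \eqref{key} is the equality of multisets
\begin{equation}\label{multi}
\{r'_k+2\}\cup\{K\}=\{r_k\}\cup\{K-d(d-1)\}.
\end{equation}
In particular the multisets
$$\mathcal E=\{A^2t_k^{-2}+B^2t_k^2\},\qquad\mathcal E'=\{A'^2t_k^{-2}+B'^2t_k^2\}$$
differ in exactly one element. Formula \eqref{cc} says that $K=r_1$, which is clear for $d=3$.

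Let $d\ge4$, so that $\mathcal E$ and $\mathcal E'$ have a common element. Each $y_i'^2$ is real. By \eqref{multi}, $r_1'$ is real, hence so is $y_1'y_2'$. If both $y_i'$ lay in $\ii\,\R$, then $\mathcal E'\le0\le\mathcal E$. The common element would force $A=B=A'=B'=0$, which is impossible. So the $y_i'$ and $b_i$ are real, and we may assume $b_1\ge b_2\ge1$ and $A'>0$.

\emph{Step 3: solution.} Put
$$\xi=\frac A{A'}=\frac{b_1b_2+1}{b_1b_2-1},\qquad\eta=\frac A{B'}=\frac{b_1+b_2}{b_1-b_2},\qquad\rho_k=\frac{t_k}{t_1}.$$
Thus $1<\xi\le\eta\le\infty$. We work in the group ring of the multiplicative group $\R_{>0}$, with basis $[x]$, and we set $[\infty]=0$. We claim that, for some $\xi',\eta'>1$,
\begin{equation}\label{ring}
(1-[\xi])(1-[\eta])\sum_k[\rho_k]=(1-[\xi'])(1-[\eta']).
\end{equation}
If $B=0$, this holds with $\eta=\eta'=\infty$, because $\{t_k/A\}$ and $\{t_k/A'\}$ differ in one element. If $B>0$, then $d$ is even and $t_{d-k}=t_k^{-1}$. An element of $\mathcal E$ determines the unordered pair $\{A/t_k,Bt_k\}$, whose product is $AB$, and likewise for $\mathcal E'$. Hence
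$$([A]+[B]-[A']-[B'])\sum_k[t_k]=[a_1]+[a_2]-[a_1']-[a_2'],\qquad a_1a_2=a_1'a_2'.$$
Dividing by the lowest term $[Bt_1]$ gives \eqref{ring}. In both cases the lowest term shows that the unmatched element of $\mathcal E$ has $k=1$. So $K=r_1$.

Call $\rho_k$, $k\ge3$, \emph{indecomposable} if it is not a product of smaller $\rho_j$. The sum $\sum_k[\rho_k]$ has a unique expansion $\prod_{x>1}(1-[x])^{-m_x}$ over a discrete set of $x$, and $m_x=1$ for each indecomposable $x$. By \eqref{ring}, every indecomposable $\rho_k$ equals $\xi$ or $\eta$. Now
$$\rho_3=\frac{\tau+1}{\tau-1},\qquad\rho_5=\frac{\tau^2+\tau-1}{\tau^2-\tau-1},\qquad\rho_7=\frac{\tau^3+\tau^2-2\tau-1}{\tau^3-\tau^2-2\tau+1}.$$
The inequality $\rho_5<\rho_3^2$ is equivalent to $\tau^2>3$. So $\rho_3$ and $\rho_5$ are both indecomposable for $d\ge7$. This excludes odd $d\ge7$, for which $\eta=\infty$.

For $d\ge8$, the inequality $\rho_7<\rho_3^2$ is equivalent to $\tau^4-4\tau^2+1>0$, that is, to $d>12$. For $d=10$ we have
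$$\rho_3^2=10.3\ldots<\rho_7=12.3\ldots<\rho_3\rho_5=20.3\ldots$$
In these cases there are three indecomposables, which is impossible.

For $d=8,12$ we get $\xi=\rho_3$ and $\eta=\rho_5$, which is (3). For $d=4,5,6$ we get $\rho_3\in\{\xi,\eta\}$, which is (1) or (2).
\end{proof}

\begin{proposition}\label{uniq2}
For $d\ge2$, the numbers $c_1,c_2$ determine $V$ up to strict isomorphism.
\end{proposition}
\begin{proof}
Let $d=2$. Since $V_1=0$, the brackets of the lifts of $\frac14(u|\a_i)^2$ agree with their Poisson brackets up to central terms. The Jacobi identity kills the mixed central term, so $V=Vir^{c_1}\otimes Vir^{c_2}$.

Let $d\ge3$. By \eqref{cc}, $c$ is determined and $c\ge2$. So $Vir^c$ and its Verma module of weight $d$ are irreducible. We may then take $U=U^*$ primary. In weights less than $2d$, $V$ is the sum of these two modules. Virasoro covariance gives
$$[U_\l U]=\kappa\,Y_0+C\,Y_1,$$
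where $\kappa,C\in\R$, and $Y_0,Y_1$ depend only on $c,d$ and have coefficients in these two modules respectively. We normalize them so that $U_{(2d-1)}U=\kappa\vac$ and $U_{(d-1)}U\in CU+Vir^c$. If $d$ is odd, then $C=0$ by skew-symmetry, and the condition $\bar U=S$ determines $\kappa$.

Let $d$ be even. First, $\kappa\ne0$. Otherwise $Vir^c$ is a quotient of $V$, so the $5\times5$ matrix $G_2$ has rank at most $2$ on the curve $w=0$. But the $b_i$ are positive, so no linear factor of \eqref{detf} for $N=2$ has multiplicity $3$.

Suppose that two algebras with the same $c_1,c_2$ have non-proportional pairs $(\kappa,C^2)$. Regard $\kappa,C$ as variables, and expand the skew-symmetry and Jacobi identities of $L,U$ in ordered monomials. They are homogeneous if $U,C,\kappa$ have degrees $1,1,2$, and the terms without $U$ vanish for $\kappa=0$. So each coefficient is a multiple of $1$, $C$ or $\kappa C$, or a linear combination of $\kappa$ and $C^2$. It vanishes for both algebras, hence identically. By the PBW theorem for non-linear Lie conformal algebras \cite{DK1}, there is a freely generated algebra $V(\kappa,C)$ for all $\kappa,C$.

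In $V(\kappa,C)$, the eigenvalue of $[U_m,U_{-m}]$ on $v$ has the form $\kappa f_m(h)+Cw\,g_m(h)$, with real polynomials $f_m,g_m$. Thus
$$\det G_1=\Theta(h)-d^2\bigl(w-Chg_1/d^2\bigr)^2,\qquad\Theta=2\kappa hf_1+C^2h^2g_1^2/d^2 .$$
The top part of $\det G_1$ is $\det\gamma$. It follows that, for real $\kappa,C$, the algebra $V(\kappa,C)$ is real of type $I_2(d)$ whenever the coefficient of $h^d$ in $\Theta$ is positive. In that case $\Theta$ is proportional to $(S_1+S_2)^2$, by \eqref{detf}. The coefficients of $S_1+S_2$ determine $y_1^2+y_2^2$ and $y_1^4+y_2^4$, hence $\{c_1,c_2\}$. Our two algebras have proportional $\Theta$, so $hf_1$ and $h^2g_1^2$ are multiples of one polynomial of degree $d$. Therefore all these real members of the family have the same $\{c_1,c_2\}$.

If $g_1\ne0$, then $V(0,1)$ is such a member, contrary to what we proved first. If $g_1=0$, keep the original $\kappa$ and let $C\in\R$ vary. Then $\det G_1$ does not change, so $w(\mu)$ is determined up to sign and up to a symmetry exchanging the two classes of walls. By Proposition \ref{unit}, for some large $h$ both $(h,1)$ and $(h,-1)$ are unitary lowest weights for every $C$. So $\kappa f_m(h)\pm Cg_m(h)\ge0$ for all $C$ and all $m\ge1$, and $g_m(h)=0$. But $g_m(h)$ is a polynomial in $m$ with leading term $m^{d-1}/(d-1)!$, a contradiction.

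Hence the two algebras are isomorphic, by rescaling $U$. The isomorphism fixes $\bar L$ and sends $S$ to $\pm S$. If the sign is negative, it exchanges the two classes of walls. Then $c_1=c_2$, so $d=4$ or $6$. By Propositions \ref{DS} and \ref{dih} and the above, both algebras are then isomorphic to $M_1\cap M_2$ with $q_1=q_2$. The reflection exchanging $\a_1$ and $\a_2$ is an automorphism of this algebra, and it corrects the sign.
\end{proof}

\section{The classification}\label{end}
\begin{theorem}\label{uniq}
Two real vertex algebras $V,V'$ of type $(\h,W)$ with the same numbers $c_\a\ge1$ are isomorphic as conformal vertex algebras.
\end{theorem}
\begin{proof}
By Propositions \ref{model} and \ref{uniq2}, the sheaves $\V$ and $\V'$ are locally strictly isomorphic on $X\setminus Z$. On this set, the sheaf $\mathcal I$ of strict isomorphisms is a torsor under the sheaf $\mathcal G$ of strict automorphisms of $\V$. Let $\mathcal G^k$ consist of the $g$ such that $g-1$ raises the filtration by $k$. By Lemma \ref{der}(a), $\mathcal G^k/\mathcal G^{k+1}=\mathcal D_k$.

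The lifts of a global section of $\mathcal I/\mathcal G^k$ to $\mathcal I/\mathcal G^{k+1}$ form a torsor under $\mathcal D_k$. By Lemma \ref{der}(b), a global lift $\Phi$ exists. It is determined by the $\Phi(U^i)$ modulo $F^{k+1}$, which extend to $X$ by Hartogs' theorem. Suppose that they are homogeneous of weight $d_i$ modulo $F^k$. Then the circle of dilations acts on the affine space of lifts. By averaging, we can make them homogeneous modulo $F^{k+1}$.

By induction we obtain elements $\Phi(U^i)\in\V'(X)$ which are homogeneous of weight $d_i$, and therefore lie in $V'$. They define a strict isomorphism $\Phi:V\to V'$. The element $\Phi(L)$ differs from the Virasoro vector of $V'$ by $Ty$ with $y\in V'_1$. Since $L_1$ kills the weight $1$ space in both algebras, $y=0$.
\end{proof}

We call a real vertex algebra \emph{exceptional} if its group acts irreducibly on $\h$ and is not crystallographic, and all $c_\a\ge1$.

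\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{dens} holds. By Propositions \ref{group} and \ref{unit}, $V$ is real of type $(\h,W)$, it is freely generated by the $U^i$, and all $c_\a\ge1$. Each irreducible factor of $W$ is the stabilizer of some point $p_j$. By Proposition \ref{model} and Theorem \ref{uniq},
$$V\cong M(\h^W)\otimes\bigotimes_jV^{p_j}.$$
So we may assume that $W$ is irreducible. Proposition \ref{dih} applies to each dihedral parabolic subgroup of $W$, again by Proposition \ref{model}.

If $W$ is of type $A$, $D$ or $E$, there is a single parameter $b$. The condition $c_\a\ge1$ means that $b^2>0$ or $|b|=1$. If $W$ is of type $B_n$, $F_4$ or $G_2$, there are two parameters. By Proposition \ref{dih}(1) they are positive, and their ratio is $\sqrt{r^\vee}$, possibly after inverting one of them. Declare short the class of roots with the larger parameter; this defines $\g$. In all these cases Proposition \ref{DS} gives a real algebra $W^k(\g)$, with $k$ as in (b), having the same $c_\a$ as $V$. By Theorem \ref{uniq}, $V\cong W^k(\g)$.

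Otherwise $V$ is exceptional. If $W$ is dihedral, Proposition \ref{dih} leaves only $d=5,8,12$, with $(b_1^2,b_2^2)$ equal respectively to
$$\Bigl(\tfrac{1+\sqrt5}2,\tfrac{1+\sqrt5}2\Bigr),\qquad\bigl(1+\sqrt2,\sqrt2\bigr),\qquad\Bigl(1+\sqrt3,\tfrac{1+\sqrt3}2\Bigr).$$
Formula \eqref{cc} gives the central charges in (c). The groups $H_3$ and $H_4$ have one class of roots and contain $I_2(5)$ as a parabolic subgroup, so all $c_\a=13+6\sqrt5$. In each case $V$ is unique, by Theorem \ref{uniq}.

Conversely, each algebra in the list is real with all $c_\a\ge1$, and so is any tensor product of them. Proposition \ref{unit} gives \eqref{dens}.
\end{proof}

\begin{remark}
By \cite[Theorem 1.1]{KMP3}, the invariant form of a conformal vertex algebra with a non-zero unitary positive energy module is positive semidefinite. So the simple quotients of all the algebras in Theorem \ref{main} are unitary, although this was not assumed.
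\end{remark}

\end{document}
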